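# The honeycomb theorem in every normed plane

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that, for every norm on the plane, a lattice tiling by centrally symmetric hexagons (possibly degenerate) has the least perimeter among all partitions into cells of unit area. No convexity or periodicity of the cells is assumed. This answers a question of Lángi and Wang, which was open even for convex cells. It also extends Hales' honeycomb theorem from the Euclidean norm to all norms. The proof uses neither Hales' theorem nor a computer.

## 1. Introduction

Write $[a,b]=\det(a,b)$, and let $|\cdot|$ denote area, or the length of an interval. Every norm on $\mathbb R^2$ has the form
$$\|v\|=\max_{\xi\in K_0}[\xi,v]$$
for an origin-symmetric convex body $K_0$, its Wulff shape. Let $H=H(K_0)$ be the least area of an origin-symmetric convex hexagon containing $K_0$, with parallelograms allowed.

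The sides of a minimal hexagon lie on supporting lines of $K_0$, so its perimeter in the norm is $2H$. Rescaled to unit area, it tiles the plane and has perimeter $2\sqrt H$. The honeycomb problem for the norm asks whether this tiling is optimal.

### Previous results

- For the Euclidean norm, optimality was proved by L. Fejes Tóth for convex cells and by Hales [H1] for arbitrary cells.
- If $K_0$ is a hexagon or a parallelogram, optimality follows from the isoperimetric inequality; see [CN, Remark 5.5] and [R].
- Cesaroni and Novaga [CN] treated general norms for tilings by lattice translates of one cell. Nobili, Novaga and Paolini classified the optimal periodic tilings with two cells for the Euclidean norm [NNP1] and the $\ell_1$ norm [NNP2].
- Lángi and Wang [LW, Question 1.1] asked whether a hexagonal tiling minimizes the average perimeter among normal *convex* tilings in every normed plane. They proved the weaker statement for the average *squared* perimeter. They obtained the perimeter statement under a Dowker-type condition on the norm. That condition fails, for example, when the unit ball is a regular octagon, decagon or 14-gon.

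To my knowledge, [LW] is the best previous result for general norms without periodicity.

### New results

Let $P(E)$ be the perimeter of a set of finite perimeter, with tangent vectors measured in the norm. A *cluster* $\mathcal E=(E_1,\dots,E_N)$ is a family of essentially disjoint sets of finite area and perimeter, called chambers. Its total interface length is
$$L(\mathcal E)=\tfrac12\Big(\sum_iP(E_i)+P\big(\textstyle\bigcup_iE_i\big)\Big).$$

**Theorem 1.** For every norm and every cluster,
$$L(\mathcal E)\ \ge\ \sqrt H\,\sum_{i=1}^N\min(1,|E_i|).$$

**Corollary 2.** The following hold in every normed plane. The hexagonal tiling above gives equality in each.

(a) Let $\mathcal G$ be a locally finite plane graph with rectifiable edges, all of whose complementary components have area at most $1$. Let $\mathcal L(r)$ be its length in the Euclidean disc $B_r$. Then $\liminf_{r\to\infty}\mathcal L(r)/(\pi r^2)\ge\sqrt H$.

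(b) Every normal convex tiling with cells of unit area has lower average perimeter at least $2\sqrt H$. Thus the question of Lángi and Wang has a positive answer.

(c) If the translates of unit-area sets $E_1,\dots,E_N$ by some lattice tile the plane, then $\sum_iP(E_i)\ge2N\sqrt H$.

### Method

We follow the strategy of [NNP1]. One passes to a true minimizer and restricts its edges by reassigning a component so that an interface disappears. One then combines pressures and turning angles with Euler's formula. With two cells this leaves finitely many configurations. With arbitrarily many cells we obtain instead a quadratic identity for the pressures, (11) below. We combine it with a new isoperimetric inequality for curvilinear polygons, Proposition 6.

The truncation $\min(1,|E_i|)$ and the idea of transferring a correction across each curved edge come from Hales [H1], who also deletes edges.

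We often use the Wulff inequality in the following form. If $Q$ is compact and convex, and a closed rectifiable curve has signed area $A\ge0$, then
$$\oint\max_{p\in Q}[p,dx]\ \ge\ 2\sqrt{|Q|A}.\tag{W}$$
For polygons, reorder the sides by direction, which does not decrease the signed area, and apply Minkowski's mixed-area inequality. The general case follows by approximation.

## 2. The family of circumscribed hexagons

Scale the norm so that $H=1$. We use two classical results of Mahler on origin-symmetric convex bodies. He states them in terms of the critical determinant, which equals $H/4$.

- **(M1)** Every such body satisfies $|K|\ge\frac{\sqrt3}2H(K)$ [M1].
- **(M2)** $K_0$ contains such a body $K$ with $H(K)=1$ for which one of the following holds. Either $K$ is a parallelogram, or $\partial K$ is $C^1$ and for every $\xi_0\in\partial K$ there are $\xi_1,\xi_2\in\partial K$ with
$$\xi_0+\xi_2=\xi_1,\qquad[\xi_0,\xi_1]=\tfrac14.$$

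The second is the theory of irreducible domains [M2], restated in [KRS, §§1–2].

Replacing $K_0$ by $K$ does not increase any length, so it suffices to prove Theorem 1 for $K$. If $K$ is a parallelogram, then $|K|=1$, so $P(E_i)\ge2\sqrt{|E_i|}$ and we are done. From now on assume the second alternative. Parametrizations of the kind below go back to Reinhardt and Mahler; see [H2].

The segment $\xi_0\xi_1$ does not lie in $\partial K$. Otherwise its line, the opposite line and the tangents at $\pm\xi_2$ would bound a parallelogram of area $1$ containing $K$. As $K$ misses a corner of it, we would get $H(K)<1$. The same applies to every side of the hexagon with vertices $\pm\xi_0,\pm\xi_1,\pm\xi_2$.

By concavity of the lengths of parallel chords, $T\xi_0:=\xi_1$ is then the *only* point $\xi\in\partial K$ with $\xi-\xi_0\in\partial K$ and $[\xi_0,\xi]>0$. The tangents at $\xi_1$ and $\xi_2$ are not parallel, so $T$ is $C^1$ by the implicit function theorem. Also $T^2\xi_0=\xi_2$ and $T^3=-\mathrm{id}$.

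Put $\xi_j=T^j\xi_0$, and parametrize $\partial K$ counterclockwise by the $T$-invariant form $dt=2\sum_{j=0}^2[\xi_j,d\xi_j]$. Then
$$\xi_j(t)=\xi_0(t+j\Lambda),\qquad \Lambda=2|K|\in[\sqrt3,2].$$
By convexity, $\xi_j'$ is a positive combination of $\xi_{j+1}$ and $\xi_{j+2}$. Differentiating $[\xi_j,\xi_{j+1}]=\frac14$ shows that
$$\xi_j'=a_{j+1}\xi_{j+1}+a_{j+2}\xi_{j+2},\qquad a_j=a_{j+3}>0,\qquad a_0+a_1+a_2=1.$$
With $D=a_0a_1+a_1a_2+a_2a_0$, we get
$$\rho_j:=[\xi_j,\xi_j']=\frac{1-a_j}4,\qquad[\xi_j',\xi_{j+1}']=\frac D4.$$
The tangents at $\xi_j$ and $\xi_{j+1}$ meet at
$$V_j=\xi_j+\frac{a_j}D\xi_j'=\xi_{j+1}-\frac{a_{j+1}}D\xi_{j+1}'.$$
These points are the vertices of a circumscribed hexagon $\mathcal H(t)$, of area $\sum_{j=0}^2 2a_j\rho_j/D=1$. Its $j$-th side $V_{j-1}V_j$ has midpoint $\xi_j$.

The *ear* over a side is the closed triangle bounded by that side and the extensions of its two neighbours. Since $\xi_j'=\xi_{j-1}'+\xi_{j+1}'$, the $j$-th ear has area $a_j^2/(2D)$.

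**Lemma 3.**

(i) The curve $V_0(t)$ bounds an origin-symmetric compact set $\Gamma$ that is star-shaped about every point of $K$. A line through the interior of $K$ meets $\partial\Gamma$ in exactly two points.

(ii) The arc of $\partial\Gamma$ from $V_{j-1}$ to $V_j$ lies in the $j$-th ear. So does the part of $\Gamma$ strictly beyond the line of the $j$-th side. The area $s$ of this part is independent of $j$ and $t$. Hence every supporting line of $K$ cuts area $s$ from $\Gamma$, and $|\Gamma|=1+6s$.

(iii) We have $1+6s\le2|K|$ and $s<0.09$. With $C=0.405$, we have $s/\Lambda\le C\rho_j(t)$ for all $j,t$.

*Proof.* (i) The point $V_j$ lies ahead of $\xi_j$ on one tangent and behind $\xi_{j+1}$ on another. Both tangents turn continuously and monotonically. So $V_j$ is continuous, has bounded variation, and satisfies $[\xi_j',dV_j]\ge0\ge[\xi_{j+1}',dV_j]$. That is,
$$dV_j=\xi_j'\,dA_j+\xi_{j+1}'\,dB_j$$
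with nonnegative measures $dA_j,dB_j$. Differentiating $V_{j-1}+V_j=2\xi_j$ gives $dB_j=dA_{j-1}$ and $dA_j+dB_{j-1}+dB_j=2\,dt$. Hence $V_j$ is Lipschitz and
$$V_j'=2\lambda_{j+1}\xi_j'+2\lambda_j\xi_{j+1}',\qquad\lambda_j=\lambda_{j+3}\ge0,\quad\lambda_0+\lambda_1+\lambda_2=1.\tag{1}$$
If $o$ is interior to $K$, then $[V_0-o,V_0']>0$ wherever $V_0'\neq0$. The curve $V_0$ is homotopic to $\xi_0$ along tangent lines, so it winds once around $o$. It is therefore a radial graph about $o$. Star-shapedness about points of $\partial K$ follows by closure.

(ii) By (i), the $j$-th side lies in $\Gamma$. A point of $\Gamma$ strictly beyond its line lies in the open cone spanned by $V_{j-1}$ and $V_j$. Otherwise the segment joining that point to $\xi_j$ would meet a bounding ray of the cone beyond the vertex, hence outside $\Gamma$. The six open cones are disjoint, so the point is not strictly beyond a neighbouring line. This gives both statements about ears. The derivative of the area cut off is
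$$\tfrac12[V_j-V_{j-1},\,V_j'+V_{j-1}']=[V_j-V_{j-1},\,\xi_j']=0.$$

(iii) By (ii), $a_j^2\ge2sD$ for each $j$. Thus $a_1a_2\ge2s\,(a_1a_2+a_0(1-a_0))$. Since $a_1a_2\le(1-a_0)^2/4$, this gives $\rho_0\ge2s/(1+6s)$. The same holds for every $\rho_j$. By (1),
$$1+6s=\int_0^\Lambda\sum_{j=0}^2[V_j,V_j']\,dt=\Lambda-2\int_0^\Lambda\sum_{j=0}^2\lambda_j\rho_j\,dt\le\Lambda\,\frac{1+2s}{1+6s}.$$
So $1+6s\le\Lambda$ and $(1+6s)^2\le2+4s$, whence $s<0.09$. Finally,
$$\frac s{\Lambda\rho_j}\le\frac{1+6s}{2\Lambda}\le\min\Big\{\frac{1+6s}{2\sqrt3},\ \frac{1+2s}{2+12s}\Big\}<0.405.$$
For the last step, use the first bound when $s\le1/15$ and the second when $s\ge1/15$. ∎

## 3. Two inequalities for an edge

Fix a vector $v\ne0$. Choose linear coordinates $(x,y)$ of determinant one with $y(p)=[p,v]/\|v\|$. Then $v$ is horizontal, horizontal length agrees with the norm, and $K$ occupies the heights $-1\le y\le1$. After a shear, the tangents to $K$ at its boundary points $(\pm d/2,0)$ are vertical.

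The hexagon with $\xi_0=(d/2,0)$ has upper vertices
$$V_0=(d/2,y_0),\qquad V_1=:Z=(x_Z,y_Z),\qquad V_2=(-d/2,y_0),$$
where $0<y_0<1\le y_Z$. By (1), $x$ is monotone on the arc of $\partial\Gamma$ from $V_0$ to $V_2$. This *upper arc* is the graph of a function $\gamma$ on $I=[-d/2,d/2]$, possibly with vertical pieces at its ends. By Lemma 3(ii), the two side arcs lie in $|y|\le y_0$.

We use the following notation.

- $g\ge0$ is the concave function on $I$ whose graph is the top of $K$.
- $w$ is the horizontal width of $\Gamma$.
- $S(h)=|\Gamma\cap\{y>h\}|$ and $S_K(h)=|K\cap\{y>h\}|$.
- $X_*=S(0)-s=\frac12+2s$.

For a nondegenerate interval $J\subset I$, put
$$M(J)=\frac1{|J|}\Big(\int_J\gamma-s\Big).$$
The tangent to $g$ above the midpoint of $J$ cuts area $s$ from $\Gamma$. Therefore
$$M(J)\le g(\operatorname{mid}J)\le1.\tag{2}$$
For $\varphi\ge0$ define
$$c(\varphi)=\max\Big\{\tfrac12,\ \sup_J\big(M(J)-\varphi|J|\big)\Big\}\in[\tfrac12,1].$$
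This function depends on the direction of $v$. It is the same for $v$ and $-v$.

Some hexagon $\mathcal H(t)$ has a side on the line $y=1$. Let $\ell^*$ be its length. Its projection $J^*$ has $M(J^*)=1$, so $c(\varphi)\ge1-\varphi\ell^*$. In particular $c(0)=1$.

**Lemma 4 (concave edges).** Let $\varphi,\tau>0$ and $c=c(\varphi)$. Let $\Omega$ be the cone from the origin over a horizontal segment of length $\tau$ at height $y=c+2\varphi\tau$. Then $|\Gamma\cap\Omega|\le s+c\tau/2$.

*Proof.* Put $\delta=\tau/y$, so that $1-2\varphi\delta=c/y>0$. If $\delta\ge\ell^*$, then
$$cy=\frac{c^2}{1-2\varphi\delta}\ge\frac{(1-\varphi\ell^*)^2}{1-2\varphi\ell^*}\ge1.$$
Cutting $\Omega$ at height $1$ then gives $|\Gamma\cap\Omega|\le s+\delta/2\le s+c\tau/2$.

Suppose $\delta<\ell^*$. Slide the segment horizontally to maximize $|\Gamma\cap\Omega|$. A maximum exists because this area tends to $0$ at infinity. Its derivative is proportional to the difference of the squared heights at which the two bounding rays leave $\Gamma$. At the maximum both rays therefore leave at the same height $h$, at points a distance $\delta h$ apart.

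If $h<1$, these points are the ends of the horizontal slice of $\Gamma$. By star-shapedness that slice has length at least $h\ell^*>h\delta$, a contradiction. So $h\ge1$, and both points lie on the upper arc. Let $J$ be the interval between their projections. Since $M(J)\le c+\varphi\delta h$,
$$|\Gamma\cap\Omega|=\frac{\delta h^2}2+\int_J(\gamma-h)\le s+\delta c\Big(h-\frac{h^2}{2y}\Big)\le s+\frac{c\tau}2.\qquad∎$$

The *bulge* of an oriented arc is the signed area enclosed by the arc followed by its reversed chord. We write $\operatorname{len}$ for the length of the arc.

**Lemma 5 (convex edges).** Suppose an arc has chord $v$ with $\ell=\|v\|\le w$, and bulge $b\in[0,2|K|]$. Put $\varphi=b/\ell^2$ and $\bar b=\min(b,X_*)$. Define $\bar h\in[0,1]$ by $S(\bar h)=s+\bar b$. Then
$$2\operatorname{len}-c(\varphi)\ell\ \ge\ \bar h\ell+b+\bar b.$$

*Proof.* The case $b=0$ is trivial, so let $b>0$. Put $\psi=\operatorname{len}/\ell\ge1$. Apply (W) to the arc closed by its chord, with $Q=K\cap\{y\ge z\}$. This gives
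$$\psi\ge z+2\sqrt{\varphi S_K(z)}\qquad(0\le z\le1).\tag{3}$$

For $0<\kappa\le d$, let $\mu(\kappa)$ be the largest mean of $g$ over a subinterval of $I$ of length $\kappa$. Set $\mu(0)=1$. The function $\mu$ is concave, because $\int_0^1g(a+\kappa r)\,dr$ is jointly concave in $(a,\kappa)$. Since $\mu(d)\ge\frac12$, we have $\mu\ge\frac34$ on $[0,d/2]$. Also
$$\mu(\kappa)\le z+S_K(z)/\kappa\qquad(0\le z\le1),\tag{4}$$
with equality when $\kappa$ is the length of the slice of $K$ at height $z$.

Call a pair $(\ell_2,M_2)$ *admissible* if it is $(0,\frac12)$ or has the form $(|J_2|,M(J_2))$. Thus $c(\varphi)$ is the supremum of $M_2-\varphi\ell_2$ over admissible pairs.

**Step 1: an exchange inequality.** We adapt Dowker's exchange argument [D]. We claim that if $(\ell_2,M_2)$ is admissible, $J_1\subset I$ and $|J_1|\ge\ell_2$, then
$$M(J_1)+M_2\le2\mu\big(\tfrac12(|J_1|-\ell_2)\big).\tag{5}$$
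For the pair $(0,\frac12)$, and when $|J_1|=\ell_2$, this follows from (2).

Otherwise let $J_i$ have endpoints $\alpha_i<\beta_i$. Put $p=(\alpha_1+\beta_2)/2$ and $p'=(\alpha_2+\beta_1)/2$, so that $p'-p=(|J_1|-|J_2|)/2>0$. Let $q$ be the affine function that agrees with $g$ at $p$ and $p'$. Put $\sigma=\max(g-q)$ and $N_i=M(J_i)-q(\operatorname{mid}J_i)$. By (2), both $N_i\le\sigma$. Moreover one of them is nonpositive:

- If $J_2\not\subset J_1$, the midpoint of $J_2$ is not between $p$ and $p'$. Then $N_2\le0$ by (2) and concavity.
- If $J_2\subset J_1$, consider $|J_1|N_1+|J_2|N_2=\sum_i\big(\int_{J_i}(\gamma-q)-s\big)$. Exchanging the right endpoints of the two intervals does not change this sum. The new intervals have midpoints $p$ and $p'$, so the sum is nonpositive by (2).

Hence $M(J_1)+M(J_2)\le2q(\frac{p+p'}2)+\sigma$. By concavity, this is at most twice the mean of $g$ between $p$ and $p'$. This proves (5).

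**Step 2: extension below height $y_0$.** Let $G=2K-Z$. For $y_0\le h<1$, let $l(h)$ be the length of the slice of $\Gamma$ at height $h$. For $-y_Z\le h\le y_0$, let $l(h)$ be the length of the slice of $G$. Both definitions give $l(y_0)=d$. Put
$$f(h)=\int_h^1l,\qquad N(h)=h+\frac{f(h)}{l(h)}.$$
We claim that, for every admissible pair with $\ell_2\le l(h)$,
$$N(h)+M_2\le2\mu\big(\tfrac12(l(h)-\ell_2)\big).\tag{6}$$
For $h\ge y_0$, $N(h)$ is the value of $M$ on the slice of $\Gamma$, so this is (5).

Let $h\le y_0$, so that $l=l(h)\ge d$. Then $f(h)=f_0+4S_K(\frac{h+y_Z}2)$, where $f_0=S(y_0)-s-|G\cap\{y>y_0\}|$. The set $G\cap\{y>y_0\}$ lies in the triangle $V_0ZV_2$, which has area $S(y_0)-2s$. So $f_0\ge0$. The equality case of (4) gives $N(h)=2\mu(l/2)-y_Z+f_0/l$. By concavity of $\mu$,
$$N(h)-N(y_0)\le2\mu(\tfrac l2)-2\mu(\tfrac d2)\le2\mu(\tfrac{l-\ell_2}2)-2\mu(\tfrac{d-\ell_2}2).$$
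Adding (6) at $y_0$ gives (6) at $h$.

**Step 3.** We claim that, whenever $f(h)\le2|K|$,
$$h+2\sqrt{\varphi f(h)}\le2\psi-c(\varphi).\tag{7}$$
This is clear for $h=1$. For $h<1$, write $f(h)=\varphi r^2$ with $r>0$, and put $l=l(h)$. We must show, for each admissible pair, that
$$U:=h+2\varphi r+M_2-\varphi\ell_2=N(h)+M_2+\varphi\big(2r-r^2/l-\ell_2\big)\le2\psi.$$
Note that $2r-r^2/l\le l$. If $l<\ell_2$, then $h>y_0$ and $U\le2$ by (2). Otherwise put $\kappa=(l-\ell_2)/2$, and define $k>0$ by $\varphi k^2=|K|/2$.

If $\kappa\le k$, choose $z\in[0,1]$ with $S_K(z)=\varphi\kappa^2$. By (6), (4) and (3),
$$U\le2\mu(\kappa)+2\varphi\kappa\le2z+4\varphi\kappa\le2\psi.$$

If $\kappa>k$, then $r\le2k<2\kappa\le l$. Use (6), and then (4) and (3) with $z=0$:
$$U\le\frac{2\varphi k^2}\kappa+\varphi\Big(4k-\frac{4k^2}l-\ell_2\Big)=4\varphi k+\varphi\ell_2\Big(\frac{2k^2}{\kappa l}-1\Big)\le4\varphi k\le2\psi.$$

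**Step 4: comparison of $f$ with $S$.** We claim that
$$f(h)\ge S(h)-s\quad(0\le h\le1),\qquad f(h)\ge X_*+|h|w\quad(-y_Z\le h\le0).\tag{8}$$

We first show that the midpoint of $p=V_0(t)$ and $p'=V_0(t')$ lies in $K$ whenever $\Lambda\le|t-t'|\le2\Lambda$. Otherwise there is a linear function $\nu$ with $\max_K\nu=1$ and $\nu(p)+\nu(p')>2$. By symmetry assume $\nu(p)>1$. The neighbours $p^\pm$ of $p$ in $\mathcal H(t)$ satisfy $\nu(p^\pm)\le2-\nu(p)<\nu(p)$, because the midpoints of the sides lie in $K$. By Lemma 3(ii), $p'$ lies in an ear contained in
$$\{p+\alpha(p^+-p)+\beta(p^--p):\ \alpha,\beta\ge0,\ \alpha+\beta\ge1\}.$$
So $\nu(p')\le2-\nu(p)$, a contradiction.

Taking one of the two points to be $Z$ shows that both side arcs lie in $G$. Hence $\Gamma\cap\{|y|\le y_0\}\subset G$, which gives the first part of (8).

For $-y_Z\le y\le y_0$, let the slice of $G$ run from $-R_-(y)$ to $R_+(y)$. Both $R_\pm$ are nonincreasing. For $|y|\le y_0$, let the slice of $\Gamma$ run from $-R(-y)$ to $R(y)$. Then $R(y)\le\min\{R_+(y),R_-(-y)\}$, and $R(y_*)=w/2$ for some $|y_*|\le y_0$.

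By monotonicity, $R_+(y)\ge w/2$ for $y\le y_*$, and $R_-(-y)\ge w/2$ for $y\ge y_*$. So $R_+(y)+R_-(-y)\ge R(y)+w/2$ for $|y|\le y_0$. It follows that
$$l(y)+l(-y)\ge R(y)+R(-y)+w\quad(0\le y\le y_0),\qquad l(y)\ge w\quad(y\le-y_0).$$
Integrating these inequalities, together with $l(y)\ge R(y)+R(-y)$, gives the second part of (8).

**Step 5: conclusion.** Since $f(1)=0$ and $f(-y_Z)\ge2|K|$, there is an $h$ with $f(h)=b$. By (7),
$$2\operatorname{len}-c(\varphi)\ell\ge h\ell+2b.$$
If $b\le X_*$, then $h\ge\bar h$ by (8). If $b>X_*$, then $\bar h=0$ and we need $h\ell+b\ge X_*$. This is clear for $h\ge0$. For $h<0$ it follows from (8) and $\ell\le w$. ∎

## 4. An inequality for a face

Consider an oriented arc with chord length $\ell>0$ and bulge $b$. Let $c=c(|b|/\ell^2)$, computed in the direction of its chord. Define its *corrected length* by
$$\operatorname{len}'=\begin{cases}2\operatorname{len}-c\ell&\text{if }b\ge0,\\ c\ell&\text{if }b<0.\end{cases}$$
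An arc with $b>0$ and its reverse thus have corrected lengths $(1+\beta)\operatorname{len}$ and $(1-\beta)\operatorname{len}$, for some $\beta\in[0,1]$. For a straight segment there is no correction.

**Proposition 6.** Suppose a closed curve of signed area $A>0$ consists of $n\ge2$ arcs with nonzero chords and bulges $b_j\le2A/3$. Then $P'=\sum_j\operatorname{len}_j'$ satisfies
$$P'^2\ge4A\big(1+s(6-n)\big).$$

*Proof.* Put $X_0=1+s(6-n)$, so that $X_0\le2X_*$. We may assume $X_0>0$. Give the index $j$ to the objects of Section 3 that belong to the $j$-th arc, with $\varphi_j=|b_j|/\ell_j^2$. Let $\sum_+$ and $\sum_-$ denote sums over the arcs with $b_j\ge0$ and $b_j<0$ respectively. Put
$$X=X_0-\sum\nolimits_+\bar b_j,\qquad Y=A-\sum\nolimits_+b_j,\qquad\Phi=\sum\nolimits_+\bar h_j\ell_j+\sum\nolimits_-c_j\ell_j\ge0.$$

**Step 1: choice of scale.** The statement is invariant under dilation of the curve. For a very small copy we have $X>0$, $Y<X$ and all $\ell_j<w_j$. Enlarge it until, for the first time, one of the following holds:

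- $X=0$;
- $Y=X$;
- $\ell_i=w_i$ for some arc with $b_i\ge0$.

This must happen, because $Y=A\to\infty$ if there is no arc with $b_i\ge0$. We work at this scale.

At most one bulge exceeds $X_*$, since otherwise $X$ would have vanished earlier. If $b_j>X_*$, then $Y\le X$ gives $A-b_j\le X_0-X_*\le X_*$. So $b_j\le2(A-b_j)\le1+4s\le2|K|$. Hence Lemma 5 applies to every arc with $b_j\ge0$, and
$$P'\ge\Phi+(A-Y)+(X_0-X).$$
It suffices to prove $\Phi\ge X+Y$, since then $P'\ge A+X_0\ge2\sqrt{AX_0}$. If $X=0$ this is clear, as $Y\le0$. So assume $X>0$.

**Step 2: a comparison body.** We construct a compact convex set $Q\subset\operatorname{conv}\Gamma$ and numbers $\tau_j\ge0$ such that
$$\max_Qy_j\le\bar h_j\ \ (b_j\ge0),\qquad\max_Qy_j\le c_j+2\varphi_j\tau_j\ \ (b_j<0),\qquad|Q|\ge X+\sum\nolimits_-\varphi_j\tau_j^2.\tag{9}$$
Note that $X=|\Gamma|-\sum_+S_j(\bar h_j)-\sum_-s$. In this step we regard the $\bar h_j$ as free parameters. By a limiting argument we may assume that they are positive.

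Let $Q_0$ be the intersection of $\operatorname{conv}\Gamma$ with the half-planes $y_j\le\bar h_j$ for $b_j\ge0$. The origin is interior to $Q_0$, and $|\Gamma\setminus Q_0|\le\sum_+S_j(\bar h_j)$. Let $Q(\tau)$ be the intersection of $Q_0$ with the half-planes $y_j\le c_j+2\varphi_j\tau_j$ for $b_j<0$.

Suppose first that the lines bounding these last half-planes are pairwise nonparallel, and are not parallel to any segment in $\partial Q_0$. The lengths of their intersections with $Q(\tau)$ are then bounded continuous functions of $\tau$. By Brouwer's theorem there is a $\tau$ for which the $j$-th length equals $\tau_j$ for every $j$. Put $Q=Q(\tau)$.

Let $\Omega_j$ be the cone over the $j$-th of these sides, taken empty if $\tau_j=0$. By Lemma 4,
$$|Q\cap\Omega_j|=\tfrac12c_j\tau_j+\varphi_j\tau_j^2\ge|\Gamma\cap\Omega_j|-s+\varphi_j\tau_j^2.$$
The cones do not overlap, and outside them $Q$ agrees with $Q_0$. Summing gives (9).

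In general, tilt the lines slightly to avoid the countably many excluded directions. By continuity and compactness, the last estimate holds with an error that tends to zero with the tilt. A subsequential limit satisfies (9).

**Step 3.** The polygon of chords has signed area $Y+\sum_-\varphi_j\ell_j^2$. If $Y<X$, then $\ell_i=w_i$ for some $i$. In that case, in the coordinates of that chord, move it up by $(X-Y)/w_i$ and insert two vertical segments. This adds $X-Y$ to the signed area. Since $Q\subset\operatorname{conv}\Gamma$, it adds at most $X-Y$ to the left side of (W).

Whether $Y<X$ or $Y=X$, we now obtain from (W), (9) and the Cauchy–Schwarz inequality
$$\Phi+2\sum\nolimits_-\varphi_j\tau_j\ell_j+X-Y\ \ge\ 2\sqrt{\Big(X+\sum\nolimits_-\varphi_j\tau_j^2\Big)\Big(X+\sum\nolimits_-\varphi_j\ell_j^2\Big)}\ \ge\ 2X+2\sum\nolimits_-\varphi_j\tau_j\ell_j.$$
Thus $\Phi\ge X+Y$. ∎

Euler's formula gives an average of at most six sides per face. This does not yet prove Theorem 1, because $\sqrt{1+s(6-n)}$ is concave in $n$. That is the obstruction met in [LW]. The pressures will compensate for it.

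## 5. An elementary inequality

For $u\in[-1,1]$ put
$$r(u)=\min\{u^2/2,\ 1-u\},\qquad\omega(u)=1-u-r(u),\qquad\eta(u)=\tfrac52\big(u^2-2r(u)\big).$$
The function $\omega$ is nonincreasing with values in $[0,\frac32]$, and $\eta$ is nondecreasing. With $u_0=\sqrt3-1$, we have $\eta(u)=0$ for $u\le u_0$ and $\omega(u)=0$ for $u\ge u_0$.

**Lemma 7.** Let $-1\le v\le u\le1$, $0\le\beta\le1$ and $0\le\zeta\le C(u-v)/2$, where $C=0.405$. Then
$$\begin{aligned}W:={}&r(u)+r(v)+(\eta(u)-\eta(v))\zeta\\&+\omega(u)\Big(1+\zeta-\sqrt{(1+\beta)^2+\zeta^2}\Big)+\omega(v)\Big(1-\zeta-\sqrt{(1-\beta)^2+\zeta^2}\Big)\ \ge\ 0.\end{aligned}$$

*Proof.* Put $\Delta=u-v\le2$ and $\sigma=u+v$. The function $W$ is concave in $(\beta,\zeta)$. For $\zeta=0$ it equals $r(u)+r(v)+\beta(\omega(v)-\omega(u))\ge0$. So we may assume $\zeta=C\Delta/2$ and $\beta\in\{0,1\}$.

**Case $\beta=1$.** Put $a=1-2\zeta\in[0.19,1]$. Then
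$$W\ge r(u)+r(v)+a\,(\omega(v)-\omega(u))-\omega(u)(\zeta+\zeta^2/4).$$
This is nonnegative if $u\ge u_0$. Otherwise it is at least
$$\tfrac14(\Delta^2+\sigma^2)+a\Delta(1+\sigma/2)-0.34\Delta\ \ge\ \Delta\big(a-0.34+\tfrac14\Delta(1-a^2)\big).$$
The last factor is nonnegative if $a\ge0.34$. If $a<0.34$, then $\Delta>1.6$ and $\frac14\Delta(1-a^2)>0.35$, so it is positive.

**Case $\beta=0$.** Here
$$W\ge W_0:=r(u)+r(v)+(\eta(u)-\eta(v))\zeta-(\omega(v)-\omega(u))\zeta-\tfrac12(\omega(u)+\omega(v))\zeta^2.$$
Let $W_1$ be the same expression with the functions $r,\omega,\eta$ replaced by $u^2/2$, $1-u-u^2/2$ and $0$. Then
$$4W_1=\Delta^2+\sigma^2-C\Delta^2(2+\sigma)-\tfrac12C^2\Delta^2\big(2-\sigma-\tfrac14(\Delta^2+\sigma^2)\big).$$
Drop the term $C^2\Delta^2\sigma^2/8$ and minimize over $\sigma\in\mathbb R$. This gives
$$4W_1\ge\Delta^2\Big(1-2C-C^2-\Delta^2\big(\tfrac14(C-\tfrac12C^2)^2-\tfrac18C^2\big)\Big)\ge\Delta^2(0.025-0.006\Delta^2)\ge0.$$

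If $u\le u_0$, then $W_0=W_1$. If $v\ge u_0$, then clearly $W_0\ge0$. It remains to treat $v<u_0<u$. Put $x=u^2/2-(1-u)>0$. Then
$$W_0=W_1+x(6\zeta-1-\zeta^2/2),$$
which is nonnegative if $\zeta\ge0.17$. If $\zeta<0.17$, then $v>-0.11$ and $\omega(v)<1.11$. Since $5\zeta<1$,
$$W_0\ge(1-u)+5x\zeta-1.21\zeta\ge\zeta\big(\tfrac52u^2-1.21\big)\ge0.\qquad∎$$

## 6. Proof of Theorem 1

Choose smooth origin-symmetric bodies $K_\varepsilon$ of positive curvature with $K\subset K_\varepsilon\subset(1+\varepsilon)K$. In this section, arc lengths and perimeters are measured in the norm of $K_\varepsilon$. The quantity $c\ell$ is still computed from $K$. Proposition 6 remains valid, since arc lengths have only increased.

The symbol $o(1)$ denotes a quantity bounded in absolute value by a function of $\varepsilon$ that tends to $0$ and is independent of the cluster.

Fix $N$ and minimize
$$\mathcal F(\mathcal E)=L_\varepsilon(\mathcal E)-\sum_{i=1}^N\min(1,|E_i|)$$
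over all clusters with $N$ chambers, some possibly empty.

### Step 1: the minimizing network

The indecomposable components of $\bigcup E_i$ have total essential diameter at most a constant times $L_\varepsilon(\mathcal E)$; see [ACMM]. Translate them, with their subdivisions, into disjoint vertical strips. This preserves the areas and does not increase $L_\varepsilon$. So a minimizing sequence can be placed in a fixed square. By compactness and lower semicontinuity, a bounded minimizer exists.

It minimizes length for its own areas. We apply the theorem of Franceschi, Pratelli and Stefani [FPS, Theorem A]: for a smooth norm whose unit ball has positive curvature, the boundary of a minimal cluster is a locally finite union of $C^1$ arcs, which meet in threes with distinct tangents.

Suppose that the minimum is negative. Then the boundary is a finite, nonempty graph.

The graph is connected, by the sliding argument of [NNP1, Theorem 2.1]. Otherwise translate an innermost component until it first touches another. The result is again a minimizer. But it either is shorter or has a point of degree at least four, a contradiction. By (W), the graph is not a single closed curve.

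Every edge separates two different chambers, counting the exterior as a chamber. So the graph is cubic and has no bridge. Each face $f$ is therefore bounded by a simple closed curve with $n_f\ge2$ edges. If there are $F$ faces, including the unbounded one, Euler's formula gives $2F-4$ vertices.

Let $P_f$ be the perimeter of $f$. For a bounded face, let $A_f$ be its area and put $m_f=\min(1,A_f)$. For the unbounded face put $m_f=0$. Then
$$\sum_fP_f=2L_\varepsilon,\qquad\sum_fm_f\ge\sum_i\min(1,|E_i|).$$

Let $e$ be an edge of a bounded face $f$. Give $f$ to the chamber on the other side of $e$. This deletes $e$, and it lowers $\sum_i\min(1,|E_i|)$ by at most $m_f$. By minimality, $\operatorname{len}(e)\le m_f$. Apply (W) to $e$ together with its reflection in the midpoint of its chord. This bounds the bulge:
$$b_e\le\frac{\operatorname{len}(e)^2}{2|K|}\le\frac{A_f}{\sqrt3}<\frac23A_f.$$
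So Proposition 6 applies to every bounded face.

### Step 2: pressures and turning

Along a smooth deformation, the one-sided derivative of $\mathcal F$ is $\max_p\big(\delta L_\varepsilon-\sum_ip_i\,\delta|E_i|\big)$. Here $p_i$ ranges over the superdifferential of $\min(1,\cdot)$ at $|E_i|$. This derivative is nonnegative for every deformation. By the minimax theorem, a single choice of $p$ makes the linear expression vanish for all deformations.

Give the exterior pressure $0$, and give each face the pressure of its chamber. Then $p_f\in[0,1]$, and $p_f>0$ implies $A_f=m_f$.

On an oriented edge $x(\cdot)$, let the *force* $\xi\in\partial K_\varepsilon$ be the point with $[\xi,x']=\|x'\|_\varepsilon$. Let $f$ be the face on the left and $f'$ the face on the right. Stationarity says that
$$d\xi=(p_f-p_{f'})\,dx,\tag{10}$$
and that the three outgoing forces at each vertex sum to zero. So an edge is straight if the two pressures agree. Otherwise it is homothetic to an arc of $\partial K_\varepsilon$, and it has positive bulge for the face of higher pressure.

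By compactness and the uniqueness of $T$, the outgoing forces at a vertex, in counterclockwise order, are within $o(1)$ of a triple $\xi_0(t),\xi_2(t),\xi_4(t)$. Transfer the parameter $t$ to $\partial K_\varepsilon$ by radial projection. As we go around a face, keeping it on the left, the parameter of the force then jumps by $\Lambda+o(1)$ at each vertex.

For an oriented edge put $z_e=(s/\Lambda)\int_edt$. This changes sign when the edge is reversed, and it is nonnegative when $p_f\ge p_{f'}$. By Lemma 3(iii), the inclusion $K\subset K_\varepsilon$ and (10),
$$|z_e|\le C\int_e\big|[\xi,d\xi]\big|=C\,|p_f-p_{f'}|\operatorname{len}(e).$$
The theorem of turning tangents gives
$$\sum_{e\subset\partial f}z_e=z_f+o(1)\,n_f,$$
where $z_f=s(6-n_f)$ for a bounded face and $z_f=s(-6-n_f)$ for the unbounded face.

### Step 3: the pressure identity

We use Maxwell's reciprocal-figure construction; compare [Mo] for Euclidean foams. By (10), the vector $\xi-(p_f-p_{f'})x$ is constant on each edge. These constants change sign under reversal and sum to zero at each vertex. Since the graph is planar, they are differences of vectors $k_f$ attached to the faces.

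With $\Psi_f(x)=p_fx+k_f$, we thus have $\xi=\Psi_f-\Psi_{f'}$ on each edge. Consequently
$$d[\Psi_f,\Psi_{f'}]=(p_f+p_{f'})[\xi,dx]-p_f[\Psi_f,dx]+p_{f'}[\Psi_{f'},dx].$$
Integrate this and sum over the edges. The right side gives $\sum_f(p_fP_f-2p_f^2m_f)$.

On the left, each vertex contributes twice the signed area of the triangle formed by the three values $\Psi_f$ there. This is the determinant of two consecutive outgoing forces, which is $\frac14+o(1)$. Since there are $2F-4$ vertices,
$$\sum_f\big(p_fP_f-2p_f^2m_f\big)=\frac{F-2}2+o(1)F.\tag{11}$$

Put $u_f=2p_f-1\in[-1,1]$ and
$$\Theta_f=m_fu_f^2+1-m_f+(1-u_f)(P_f-2m_f).$$
Expanding gives $\Theta_f=2(P_f-2m_f)-2(p_fP_f-2p_f^2m_f)+1$. So (11) becomes
$$\sum_f\Theta_f=4\Big(L_\varepsilon-\sum_fm_f\Big)+2+o(1)F.\tag{12}$$

### Step 4: a lower bound for $\sum\Theta_f$

Fix a face and drop the index $f$. Evaluate the functions $r,\omega,\eta$ of Section 5 at $u=u_f$. Then
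$$\Theta=\omega(P-2m)+rP+m(u^2-2r)+1-m.$$
We have $0\le u^2-2r\le1$ and $z\le4s<0.36$. Hence
$$m(u^2-2r)+1-m\ \ge\ \max\{u^2-2r,\ 1-m\}\ \ge\ \eta z+\tfrac1{10}(1-m).$$

Next, $P'^2\ge4m(m+z)$. For a bounded face this follows from Proposition 6, and for the unbounded face it is trivial. By the triangle inequality,
$$2m+z\le\sqrt{P'^2+z^2}\le\sum_{e\subset\partial f}\sqrt{\operatorname{len}'(e)^2+z_e^2}+o(1)n.$$
Combining these estimates,
$$\Theta\ge\frac{1-m}{10}+\sum_{e\subset\partial f}\Big(r\operatorname{len}(e)+\eta z_e+\omega\Big(\operatorname{len}(e)+z_e-\sqrt{\operatorname{len}'(e)^2+z_e^2}\Big)\Big)-o(1)n.$$

Now sum over the faces. Consider an edge whose two faces have values $u\ge v$. By Step 2 and the definition of corrected length, its pairs $(\operatorname{len}',z_e)$ for these two faces are
$$(1+\beta,\ \zeta)\operatorname{len}(e)\qquad\text{and}\qquad(1-\beta,\ -\zeta)\operatorname{len}(e),$$
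with $0\le\beta\le1$ and $0\le\zeta\le C(u-v)/2$. Its total contribution is $W\operatorname{len}(e)$, which is nonnegative by Lemma 7. Since $\sum_fn_f<6F$, we conclude that
$$\sum_f\Theta_f\ge\tfrac1{10}\sum_f(1-m_f)-o(1)F.\tag{13}$$

### Step 5: conclusion

Write $F=\sum_f(1-m_f)+\sum_fm_f$. For small $\varepsilon$, (12) and (13) give
$$L_\varepsilon\ge(1-o(1))\sum_fm_f-\tfrac12\ge(1-o(1))\sum_i\min(1,|E_i|)-\tfrac12.$$
Hence $\min\mathcal F\ge-\frac12-o(1)N$. This also holds trivially if the minimum is nonnegative.

Let $\varepsilon\to0$. For the norm of $K$, every cluster then satisfies
$$L(\mathcal E)\ge\sum_i\min(1,|E_i|)-\tfrac12.$$
Given a cluster, make it bounded as in Step 1, and apply this inequality to $k$ widely separated copies of it. Dividing by $k$ and letting $k\to\infty$ removes the constant $\frac12$. This proves Theorem 1. ∎

## 7. Proof of Corollary 2

(a) Fix $R>1$ and let $r\ge1$. Suppose a cell meets $B_r$ and is not contained in $B_{r+R}$. It then meets every centred circle of intermediate radius. As its area is at most $1$, it contains the whole circle only for a set of radii of measure less than $1$. So its boundary has Euclidean length at least $R-1$ in $B_{r+R}$.

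There are therefore at most $c_0\mathcal L(r+R)/(R-1)$ such cells, where $c_0$ depends only on the norm. Theorem 1, applied to the cells contained in $B_{r+R}$, gives
$$\mathcal L(r+R)\ge\sqrt H\Big(\pi r^2-\frac{c_0\,\mathcal L(r+R)}{R-1}\Big).$$
Rearrange, let $r\to\infty$, and then let $R\to\infty$.

(b) The lower average perimeter is the lower limit, as $r\to\infty$, of the mean perimeter of the cells contained in $B_r$. In a normal convex tiling the cells have uniformly bounded diameter and perimeter. So $B_r$ contains $\pi r^2+O(r)$ cells, and their union has perimeter $O(r)$. Apply Theorem 1 to these cells.

(c) We may assume that all perimeters are finite. Apply Theorem 1 to the translates of $E_1,\dots,E_N$ by a $k\times k$ block of lattice vectors. Each fixed interface of a generator has only $O(k)$ translates on the boundary of the union. The interface lengths are summable, so the union has perimeter $o(k^2)$ by dominated convergence. Divide by $k^2$ and let $k\to\infty$. ∎
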